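\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Id}{\mathrm{Id}}

\title{\bf Strong law of large numbers for the signed Riesz capacity of the Wiener sausage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
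We determine the almost sure asymptotics of the capacity of the Wiener sausage for the vector kernel $x/|x|^3$. This capacity is critical for the Brownian path in every dimension $d\ge3$, and for $d=3$ it is the Lipschitz harmonic capacity. It grows like $t/\sqrt{\log t}$, with a constant given by the solution of $\Delta v=v^3$ that blows up on the unit sphere.
\newline
MSC 2020 \emph{subject classifications.} Primary 60J65, 60F15, 31B15, 42B20.
\end{abstract}

\section{Introduction}

Let $(\beta_s,s\ge0)$ be a standard Brownian motion in $\R^d$, with $d\ge3$, and let
\[
W_r[0,t]=\{x\in\R^d:\ |x-\beta_s|\le r\text{ for some }s\le t\}
\]
be its Wiener sausage. Asselah, Schapira and Sousi \cite{ASS} showed that for $d=4$ the Newtonian capacity of $W_r[0,t]$ is almost surely equivalent to a constant times $t/\log t$. Up to normalisation, that capacity is the largest mass of a measure on the sausage whose convolution with $|x|^{-2}$ is at most one. The logarithm appears because the exponent $2$ is also the dimension of the path.

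A second classical capacity has the same homogeneity. It is built from the signed Riesz kernel
\[
k(x)=\frac{x}{|x|^3},\qquad RT=k*T.
\]
Let $K\subset\R^d$ be compact and let $e\in\R^d$ satisfy $|e|\le1$. Call a real distribution $T$ \emph{admissible} for $(K,e)$ if it is supported in $K$ and $\|e+RT\|_\infty\le1$, and set
\begin{equation}\label{def.cap}
\gamma(K,e)=\sup\{\av{T,1}:\ T\text{ admissible for }(K,e)\},\qquad \gamma(K)=\gamma(K,0).
\end{equation}
We write $\gamma_+(K,e)$ when the supremum is restricted to positive measures. The quantity $\gamma(K)$ is the signed Riesz, or Calder\'on--Zygmund, capacity of order two \cite{Vol,Prat}. In dimension three $RT$ is the electric field of the charge $T$. Thus $\gamma(K,e)$ is the largest charge that $K$ can hold in a uniform external field $e$, if the total field may nowhere exceed one. In that dimension $\gamma(K)$ is, up to normalisation, Paramonov's Lipschitz harmonic capacity \cite{Par}, the counterpart in space of analytic capacity.

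To state the result, let $w$ solve $w''+\frac{d-1}{\rho}w'=w^3$ with $w(0)=1$ and $w'(0)=0$. It blows up at a finite radius $\rho_d$ (see Lemma~\ref{lem.profile}). Then $v(x)=\rho_d\,w(\rho_d|x|)$ satisfies
\[
\Delta v=v^3\ \text{ for }|x|<1,\qquad v(x)\to\infty\ \text{ as }|x|\to1 .
\]
Put $g=1/v$, with $g=0$ on the unit sphere, and define $\sigma_d>0$ by
\[
\sigma_d^2=\frac{8}{d(d-1)(d-2)}.
\]

\begin{theorem}\label{theo.main}
Let $d\ge3$ and $r>0$. Almost surely, and in $L^p$ for every $p<\infty$,
\begin{equation}\label{SLLN}
\lim_{t\to\infty}\ \frac{\sqrt{\log t}}{t}\,\gamma(W_r[0,t])\ =\ \frac1{\rho_d}\sqrt{\frac{d(d-1)(d-2)}8}.
\end{equation}
More generally, in the same senses and uniformly in $|e|\le1$,
\begin{equation}\label{SLLN.e}
\lim_{t\to\infty}\frac{\sqrt{\log t}}{t}\,\gamma(W_r[0,t],e)
=\lim_{t\to\infty}\frac{\sqrt{\log t}}{t}\,\gamma_+(W_r[0,t],e)=\frac{g(e)}{\sigma_d}.
\end{equation}
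\end{theorem}

\begin{remark}
In dimension four $v$ is the Loewner--Nirenberg solution $2\sqrt2/(1-|x|^2)$, see \cite{LN}, and the limit in \eqref{SLLN.e} is $\sqrt{3/8}\,(1-|e|^2)$. In dimension three the limit in \eqref{SLLN} is $\sqrt3/(2\rho_3)$, where numerically $\rho_3\approx2.575$.
\end{remark}

\begin{remark}
The normalisation has a simple explanation. At a typical point of the path, each dyadic scale contributes a term of order one to the field of the occupation measure. These terms are centred, so their sum has order $\sqrt{\log t}$, rather than $\log t$ as for a positive kernel. For the same reason the sum is not concentrated, whereas the constraint in \eqref{def.cap} must hold everywhere. The charge therefore has to adapt to the field at all scales, and the equation $\Delta v=v^3$ comes from this adaptation.
\end{remark}

Capacities of random paths for \emph{positive} kernels are well understood. Pemantle, Peres and Shapiro \cite{PPS} estimated them up to constants for all decreasing kernels. In the Newtonian case, the work of Lawler \cite{Law} has been followed by laws of large numbers, fluctuation results and laws of the iterated logarithm \cite{ASS,ASS2,Sch,DO}. These rely on hitting probabilities and on positivity of the kernel, neither of which is available for $\gamma$.

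For \emph{signed} kernels, the theory goes back to Tolsa's solution of Painlev\'e's problem \cite{Tol03}. Volberg \cite{Vol} (in codimension one) and Prat \cite{Prat} showed that $\gamma$ and $\gamma_+$ are comparable. Eiderman, Nazarov and Volberg \cite{ENV} bounded them below by Wolff potentials. In codimension one, D\k{a}browski and Tolsa \cite{DT} describe them in metric terms, up to constants. The results closest to ours concern the $n$-th generation of a Cantor set of critical dimension, whose capacity has order $n^{-1/2}$. This is due to Mateu, Tolsa and Verdera \cite{MTV} for analytic capacity, and to Mateu and Tolsa \cite{MT,Tol11} for Riesz kernels; see \cite{CDD,JMMR} for recent extensions. All these estimates hold up to multiplicative constants, and we know of no published result that identifies the constant for a critical set. Theorem~\ref{theo.main} does so for a set which is connected and has no separation between its parts. It also shows that $\gamma/\gamma_+$ tends to one there.

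The proof gives the following quantitative form of the theorem.

\begin{proposition}\label{prop.dev}
For all $r,\kappa,n>0$ and all large $t$, with probability at least $1-(\log t)^{-n}$, one has for every $|e|\le1$,
\[
\frac{g(e)}{\sigma_d}-\kappa\ \le\ \frac{\sqrt{\log t}}t\,\gamma_+(W_r[0,t],e)\ \le\ \frac{\sqrt{\log t}}t\,\gamma(W_r[0,t],e)\ \le\ \frac{g(e)}{\sigma_d}+\kappa .
\]
\end{proposition}

The external field is needed even for the proof of \eqref{SLLN}, since it is what closes an induction on scales. Let $F(e)$ be the charge per unit time that the sausage can hold in the field $e$. In the variable $\tau=\sigma_d^2\log t$, this function evolves approximately by
\begin{equation}\label{flow}
\partial_\tau F=\LL F,\qquad \LL F:=\tfrac12F^2\Delta F-F\,|\nabla F|^2 ,
\end{equation}
and $g/\sqrt\tau$ is a self-similar solution. We make this rigorous by propagating sub- and supersolutions, in the spirit of Barles and Souganidis \cite{BS}. Two tools are borrowed from harmonic analysis. The first is Vitushkin's localisation, extended to Riesz kernels in \cite{MPV,Prat}; we need a version that loses only a factor $1+o(1)$. The second is the $T1$ theorem of Nazarov, Treil and Volberg \cite{NTV} for suppressed kernels, which we use only on error terms.

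Section~\ref{sec.prelim} collects the deterministic tools. Section~\ref{sec.step} proves the induction step, assuming some estimates on the field of the occupation measure, which are established in Section~\ref{sec.field}. The induction is carried out in Section~\ref{sec.final}.

\section{Preliminaries}\label{sec.prelim}

\subsection{Notation and basic estimates}

We write $\B(x,r)$ for the closed ball, and $\bP_x$ for the law of $\beta$ started at $x$. Cubes are closed and parallel to the axes. For a set of times $I$, let $|I|$ be its length and $\mu_I(S)=|\{s\in I:\beta_s\in S\}|$ its occupation measure. We abbreviate $\mu_t=\mu_{[0,t]}$.

Set $k_r(x)=x/(|x|\vee r)^3$. When $|x-x'|$ is at most a constant multiple of $r$, and $\nu$ is a positive measure,
\begin{equation}\label{kernel}
|k_r(x)-k_r(x')|\le\frac{Cr}{(r+|x|)^3},\qquad
\int\frac{r\,d\nu(y)}{(r+|x-y|)^3}\le C\sup_{\rho\ge r}\frac{\nu(\B(x,\rho))}{\rho^2}.
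\end{equation}
We recall that
\begin{equation}\label{hit}
\bP_x(\beta\text{ hits }\B(0,r))=1\wedge(r/|x|)^{d-2}.
\end{equation}
We also use Khas'minskii's lemma: if $V\ge0$ and $\bE_y\int_0^\infty V(\beta_s)\,ds\le m$ for all $y$, then
\begin{equation}\label{khas}
\bP_x\Big(\int_0^\infty V(\beta_s)\,ds>um\Big)\le2e^{-u/2}\qquad\text{for all }x\text{ and }u>0 .
\end{equation}

\begin{lemma}\label{lem.profile}
One has $\rho_d<\infty$. In the open unit ball $g$ is smooth, $|\nabla g|\le1$, and $\LL g=-g/2$. For $a>0$, one has $\LL(g-a)\ge-(g-a)/2$ on $\{g>a\}$.
\end{lemma}

\begin{proof}[\bf Proof]
From $\rho^{d-1}w'(\rho)=\int_0^\rho u^{d-1}w(u)^3du$ we see that $w$ increases and that $w'\le\rho w^3/d$. Hence $w''\ge w^3/d$, and $w$ blows up. The function $2(w')^2-w^4$ is nonincreasing and starts at $-1$, so $2|\nabla g|^2\le1$. The equation for $v$ reads $g\Delta g=2|\nabla g|^2-1$, which gives $\LL g=-g/2$ and $\Delta g\le0$. Finally $\LL(g-a)=-\frac12(g-a)(1+a\Delta g)$.
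\end{proof}

\subsection{On capacity}

The capacities are monotone in $K$, invariant under translations, and multiplied by $\lambda^2$ when $K$ is dilated by $\lambda$. Also $\gamma(K,e)\le2\gamma(K)$. The admissible distributions form a convex set containing $0$.

Put $m=d-2$, $q=2d$ and $q'=q/(q-1)$. The Fourier transform of $k$ is a multiple of $\xi|\xi|^{1-d}$. Hence $\av{T,\psi}=\int RT\cdot \mathcal A\psi$ for compactly supported $T$ and $\psi\in C_c^\infty$, where $\mathcal A$ is a constant times $\nabla(-\Delta)^{(d-3)/2}$. For odd $d$, this is a differential operator of order $m$. For even $d$, $\mathcal A\psi$ is a multiple of the usual Riesz transform of $\Delta^{m/2}\psi$, and it decays like $|x|^{-d-m}\|\psi\|_1$. In both cases $\|\mathcal A\psi\|_1+\|\mathcal A\psi\|_{q'}\le C\|\nabla^m\psi\|_{q'}$ if $\psi$ is supported in $\B(0,3)$. For such $\psi$,
\begin{equation}\label{test}
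|\av{T,\psi}|\le C\,\|\nabla^m\psi\|_{q'}\,\min(\|RT\|_\infty,\|RT\|_q).
\end{equation}
By scaling, if $\psi$ is supported in a ball of radius $\rho$, then
\begin{equation}\label{test2}
|\av{T,\psi}|\le C\rho^{2}\,\|\rho^m\nabla^m\psi\|_\infty\,\|RT\|_\infty .
\end{equation}
With the partition of unity of Harvey and Polking \cite[Lemma 3.1]{HP}, this gives the standard bound
\begin{equation}\label{content}
\gamma(K)\le C\sum_i\rho_i^2\qquad\text{if $K$ is covered by open balls of radii $\rho_i$.}
\end{equation}
By \eqref{test2} and weak compactness, $\gamma$ and $\gamma_+$ are upper semicontinuous in $(K,e)$. This makes the events considered below measurable.

Write $\|\varphi\|_*$ for the norm in the Sobolev space $W^{m,4d}$. Part (a) below is a form of the localisation lemma of \cite{MPV,Prat}.

\begin{lemma}\label{lem.loc}
Let $T$ have compact support and $\|RT\|_\infty\le1$. Let $\varphi$ be smooth and supported in $\B(0,1)$.
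\begin{enumerate}
\item[(a)] One has $\|R(\varphi T)\|_\infty\le C\|\varphi\|_*$.
\item[(b)] If $T$ is supported in $\B(0,2)$, then $\|R(\varphi T)-\varphi RT\|_\infty\le C\|\varphi\|_*\|RT\|_q$.
\item[(c)] If $T$ is supported in a compact set $K\subset\B(0,1/2)$, then $\|RT\|_q^q\le C\gamma(K)$, and
\[
|RT(x)-\av{T,1}k(x)|\le C\gamma(K)|x|^{-3}\qquad\text{for }|x|\ge2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof]
For (a) and (b) we may mollify, and so assume that $T$ is smooth. Let $\chi$ be smooth, equal to $1$ on $\B(0,5/2)$ and supported in $\B(0,3)$. Then
\[
R(\varphi T)(x)-\varphi(x)R(\chi T)(x)=\av{T,\psi_x},\qquad \psi_x(y)=(\varphi(y)-\varphi(x))\chi(y)k(x-y).
\]
Morrey's inequality gives $|\varphi(y)-\varphi(x)|\le C\|\varphi\|_*|x-y|^{3/4}$. So for $|x|\le4$,
\[
|\nabla^m\psi_x(y)|\le C\|\varphi\|_*|x-y|^{3/4-d}+C\sum_{j=1}^m|\nabla^j\varphi(y)|\,|x-y|^{1-d}.
\]
H\"older's inequality then gives $\|\nabla^m\psi_x\|_{q'}\le C\|\varphi\|_*$, a bound which is clear for $|x|>4$. Now (b) follows from \eqref{test}.

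For (a), it remains to bound $R(\chi T)$ on $\B(0,1)$, or equivalently $u=R((1-\chi)T)$. Split $1-\chi$ smoothly over dyadic annuli. By \eqref{test2}, the annulus of radius $2^j$ contributes $O(2^{-j})$ to $\nabla u$, so $\nabla u$ is bounded on $\B(0,1)$. The integral of $R(\chi T)$ against a fixed smooth probability density $\varrho$ on $\B(0,1)$ equals $-\av{T,\chi\,(k*\varrho)}$, and is bounded by \eqref{test}. Thus $u$ has bounded mean and bounded oscillation, which proves (a).

For (c), fix a smooth $\chi_0$ supported in $\B(0,1)$ and equal to $1$ near $\B(0,1/2)$. For smooth $\psi$, part (a) and the definition of $\gamma$ give
\[
|\av{T,\psi}|=|\av{\chi_0\psi T,1}|\le C\gamma(K)\|\chi_0\psi\|_* .
\]
The choice $\psi=k(x-\cdot)-k(x)$ gives the second claim. Next take $\psi=\sum_ik_i*V_i$, where $k_i$ are the coordinates of $k$, and $V$ is a smooth vector field supported in $\B(0,2)$ with $|V|\le1$. The Calder\'on--Zygmund inequality gives $\|\chi_0\psi\|_*\le C$. Hence $\int_{\B(0,2)}|RT|\le C\gamma(K)$. The first claim follows, since $|RT|\le1$, $\gamma(K)\le C$, and $|RT(x)|\le C\gamma(K)|x|^{-2}$ for $|x|\ge2$.
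\end{proof}

We now cut a charge into pieces that are almost admissible, each in its own external field. Let $h>0$ and $0<\theta\le1/10$. For $z\in h\Z^d$, let $Q_z^-\subset Q_z\subset Q_z^+$ be the cubes with centre $z$ and sides $(1-\theta)h$, $h$ and $(1+\theta)h$. Fix a smooth partition of unity $\varphi_z=\varphi((\cdot-z)/h)$, with $\varphi_z\ge0$ supported in $Q_z^+$ and $\varphi$ depending only on $\theta$.

\begin{lemma}\label{lem.cut}
Let $T$ be admissible for $(K,e)$, and define
\begin{gather*}
T_z=\varphi_zT,\qquad q_z=\av{T_z,1},\qquad \gamma_z=\gamma(K\cap Q_z^+),\\
e_z=e+\sum_wq_w\,k_h(z-w),\qquad D_z=\sum_w\frac{h\,\gamma_w}{(h+|z-w|)^3}.
\end{gather*}
Then $|q_z|\le C_\theta\gamma_z$. If $D_z\le1$, then $\|e_z+RT_z\|_\infty\le1+C_\theta D_z^{1/q}$.
\end{lemma}

\begin{proof}[\bf Proof]
We may take $h=1$ and $z=0$. Lemma~\ref{lem.loc} is applied after dilations depending only on $d$. By (a), $\|RT_w\|_\infty\le C_\theta$ for all $w$, and so $|q_w|\le C_\theta\gamma_w$.

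Let $T'=\sum_{|w|\le10d}T_w$. By (c) and \eqref{kernel}, we have $\|RT'\|_q\le C_\theta D_0^{1/q}$, and $|e+R(T-T')-e_0|\le C_\theta D_0$ on $Q_0^+$. Therefore $|e_0+RT'|\le1+C_\theta D_0$ almost everywhere on $Q_0^+$. Averaging over this cube gives $|e_0|\le1+C_\theta D_0^{1/q}$. Finally $T_0=\varphi_0T'$, so (b) yields, uniformly on $\R^d$,
\[
e_0+RT_0=(1-\varphi_0)\,e_0+\varphi_0\,(e_0+RT')+O(C_\theta D_0^{1/q}).
\]
The first two terms form a convex combination, and the lemma follows.
\end{proof}

\subsection{On singular integrals}

Write $R_\rho\nu(x)=\int_{|x-y|>\rho}k(x-y)\,d\nu(y)$ and $R_*\nu=\sup_{\rho>0}|R_\rho\nu|$. The following result is due to Nazarov, Treil and Volberg.

\begin{theorem}\label{theo.NTV}
Let $\nu$ be a finite positive measure, let $\Phi:\R^d\to[0,\infty)$ be $1$-Lipschitz, and set $G=\{\Phi=0\}$. Suppose that for every $x$, one has $\nu(\B(x,\rho))\le c_0\rho^2$ for $\rho\ge\Phi(x)$, and $|R_\rho\nu(x)|\le c_0$ for $\rho>\Phi(x)$. Then for $1<p<\infty$, the operator $f\mapsto R_*(f\nu|_G)$ is bounded on $L^p(\nu|_G)$, with a bound depending only on $d$, $p$ and $c_0$.
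\end{theorem}

For the operators $R_\rho$ this is the $T1$ theorem for suppressed kernels \cite{NTV,Vol}, in the form stated in \cite[Theorem 2.4]{RT}. The passage to $R_*$ is the Cotlar inequality of \cite{NTV98}. We need a version truncated at a scale $h$.

\begin{lemma}\label{lem.T1}
Let $\nu$ be a finite positive measure and $G$ a Borel set. Suppose that $\nu(\B(x,r))\le\lambda r^2$ and $|k_r*\nu(x)|\le\lambda$ for all $x\in G$ and $r\ge h$. Then for $1<p<\infty$ and $f$ vanishing outside $G$,
\[
\Big\|\sup_{r\ge h}|k_r*(f\nu)|\Big\|_{L^p(\nu|_G)}\le C_p\,\lambda\,\|f\|_{L^p(\nu)}.
\]
\end{lemma}

\begin{proof}[\bf Proof]
Take $\lambda=1$. Let $u$ be the uniform probability measure on $\B(0,h)$, and put $\nu'=\nu*u$. If $|x-x'|\le h$, $\rho>0$ and $r=\rho\vee h$, then $|R_\rho u(x'-y)-k_r(x-y)|\le Cr/(r+|x-y|)^3$. So by \eqref{kernel}, for $x\in G$ and any $f$,
\begin{equation}\label{smooth}
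\big|R_\rho((f\nu)*u)(x')-k_r*(f\nu)(x)\big|\le C\,\mathcal M f(x).
\end{equation}
Here $\mathcal M$ is the centred maximal operator of $\nu$, which is bounded on $L^p(\nu)$ by Besicovitch's theorem.

Taking $f=1$ shows that $R_*\nu'\le C$ on $G'=G+\B(0,h)$. Also $\nu'(\B(x',\rho))\le C\rho^2$ for all $x'\in G'$ and $\rho>0$. Comparing any point with a nearby point of $G'$, we see that Theorem~\ref{theo.NTV} applies to $\nu'$, with $\Phi$ the distance to $G'$. If $f$ vanishes outside $G$, then $(f\nu)*u=f'\nu'$, where $f'$ vanishes outside $G'$ and $\|f'\|_{L^p(\nu')}\le\|f\|_{L^p(\nu)}$. By \eqref{smooth}, $\sup_{r\ge h}|k_r*(f\nu)(x)|\le R_*(f'\nu')(x')+C\mathcal Mf(x)$. Take $p$-th powers, average over $x'\in\B(x,h)$, and integrate over $x\in G$.
\end{proof}

\section{On the Change of Scale}\label{sec.step}

\subsection{Statement of the result and sketch of proof}

Fix $a\in(0,g(0))$. For $|e|\le1$ let $F^+(e)=(1+a)\,g(e/(1+a))$, and extend $F^+$ to a smooth nonnegative function with compact support. On $U=\{g>a\}$ let $F^-=g-a$. By Lemma~\ref{lem.profile},
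\begin{equation}\label{subsuper}
F^+>0\ \text{ and }\ \LL F^+=-F^+/2\ \text{ on }\B(0,1),\qquad \LL F^-\ge-F^-/2\ \text{ on }U .
\end{equation}

Set $b=3d+12$ and fix $A\ge11b$. Let $\eps,\eta\in(0,1]$ and $\zeta\ge0$. For a cube $S$ of side $\lambda$, consider the two properties
\begin{align}
\gamma(W_{\lambda\eps}[0,\zeta]\cap S,e)&\le\eta\,F^+(e)\,\big(\mu_\zeta(S)+\eta^b\lambda^2\big)&&\text{for all }|e|\le1,\label{good+}\\
\gamma_+(W_{\lambda\eps}[0,\zeta]\cap S,e)&\ge\eta\,F^-(e)\,\big(\mu_\zeta(S)-\eta^b\lambda^2\big)&&\text{for all }e\in U.\label{good-}
\end{align}
We call $S$ \emph{good} if it satisfies \eqref{good+} when dealing with the upper bound, and \eqref{good-} when dealing with the lower bound. Otherwise $S$ is \emph{bad}. With $Q=[-\frac12,\frac12]^d$, the two induction hypotheses are
\[
H^\pm(\eps,\eta):\qquad \bP_x(Q\text{ is bad})\le\eta^A\quad\text{for all }x\in\R^d\text{ and }\zeta\ge0 .
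\]
By scaling, the same bound then holds for every cube.

Given a small $\delta>0$, we set
\begin{equation}\label{param}
\theta=\delta^2,\qquad N=\frac{\delta}{2\sigma_d^2\,\eta^2},\qquad h=e^{-N},\qquad \ell=\eta^{4b}.
\end{equation}
We assume $\delta\le2\sigma_d^2$, so that $N\le\eta^{-2}$. As $\eta\to0$, the mesh $h$ becomes smaller than any power of $\eta$.

\begin{proposition}\label{prop.step}
Let $\delta$ be small enough, depending only on $d$ and $a$. There is $\eta_0=\eta_0(d,a,\delta,A)>0$ such that for all $\eta\le\eta_0$ and $\eps\in(0,1]$,
\[
H^\pm(\eps,\eta)\ \Longrightarrow\ H^\pm(\eps',\eta'),\qquad\text{where}\quad
\eps'=(1\pm\theta)h\eps,\quad \eta'=\big(1-\tfrac\delta2\pm\delta^{5/4}\big)\eta .
\]
\end{proposition}

Here is the idea. Divide $Q$ into cubes of side $h$, and describe the charge at that scale by a density $\eta f(s)$ in time. Call $\K f$ the field that it creates. The induction hypothesis says roughly that the only constraint is $f\le F(e+\K f)$. Our choice of $h$ makes the operator $\K$ of size $\sqrt\delta$, and gives $\K1$ the covariance $\delta\,\Id$. Now expand $F$ at $e$ and average in time. The second order term gives $\frac\delta2F^2\Delta F$. The first order term gives $-\delta F|\nabla F|^2$, because $\K$ is antisymmetric and $f$ is correlated with $\K1$. Together they make one step of \eqref{flow}.

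From now on, constants $C$ depend only on $d$ and $a$, while $C_\theta$ may also depend on $\delta$. The parameter $\eta$ is always small enough in terms of $d,a,\delta,A$.

\subsection{Proof of Proposition~\ref{prop.step}}

A \emph{block} is a time interval $[j\ell,(j+1)\ell]$, with $j\ge0$ an integer, during which $\beta$ visits $\B(0,d)$. Let $I$ be a nonempty finite union of blocks. We write $\av f$ for the average of $f$ over $I$, and from now on $\|f\|_p=\av{|f|^p}^{1/p}$. For $s\in I$ define
\begin{gather*}
\K f(s)=\eta\int_Ik_h(\beta_s-\beta_u)f(u)\,du,\qquad
\K_*f(s)=\eta\sup_{r\ge h}\Big|\int_Ik_r(\beta_s-\beta_u)f(u)\,du\Big|,\\
\Psi=\K1,\qquad \Theta(s)=\sup_{r\ge h}\frac{\mu_I(\B(\beta_s,r))}{r^2}.
\end{gather*}
For $z\in h\Z^d$, let $B_z=\B(z,2dh)$. Whether $Q_z^\pm$ is good depends only on the part of the path inside $B_z$.

We use three lemmas. The first describes the path at scales larger than $h$.

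\begin{lemma}\label{lem.path}
For every starting point, the following holds with probability at least $1-\eta^{A+1}$. The blocks during which $\beta$ comes within distance $2dh$ of $\partial Q$ have total length at most $\eta^{b+2}$. Moreover, for every nonempty union of blocks $I$:
\begin{enumerate}
\item[(i)] $\|\K_*f\|_p\le C\sqrt\delta\,\|f\|_{2p}$ for $p\in\{2,4\}$ and all $f$;
\item[(ii)] $|\av{\Psi\otimes\Psi}-\delta\,\Id|\le\delta^2$;
\item[(iii)] $\Theta\le\eta^{-1/2}$, except on a proportion at most $\eta^b$ of $I$;
\item[(iv)] $\int_I(h\vee|y-\beta_u|)^{-2}du\le\eta^{-5}$ for all $y$, and $\beta(I)$ meets at most $\eta^{-3d}|I|h^{-2}$ balls $B_z$;
\item[(v)] $\beta_s$ lies in the interior of some $Q_z^-$, except for a proportion at most $C\theta$ of $s\in I$.
\end{enumerate}
\end{lemma}

The second lemma is the only place where the induction hypothesis enters.

\begin{lemma}\label{lem.bad}
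Assume $H^\pm(\eps,\eta)$. For every starting point and every $\zeta$, with probability at least $1-\eta^{A+1}$, at most $\eta^b\ell h^{-2}$ of the cubes $Q_z^\pm$ with $|z|\le d$ are bad.
\end{lemma}

The third lemma is the expansion described above.

\begin{lemma}\label{lem.exp}
Assume (i) and (ii) of Lemma~\ref{lem.path}. Let $e\in\R^d$, $F:\R^d\to\R$ and $f:I\to\R$. Suppose that $f$, $F$ and the first three derivatives of $F$ are bounded by $C_0$. Set $\omega=F(e+\K f)-f$. Then
\[
\big|\av f+\av\omega-F(e)-\delta\,\LL F(e)\big|\ \le\ \tfrac12\av{|\omega|}+C_1\delta^{4/3},
\]
where $C_1$ depends only on $d$, $C_0$ and the constant in (i).
\end{lemma}

Lemmas~\ref{lem.bad} and~\ref{lem.exp} are proved in Section~\ref{sec.lemmas}, and Lemma~\ref{lem.path} in Section~\ref{sec.field}. Since $2\eta^{A+1}\le(\eta')^A$, it is enough to show that on the events of the first two lemmas, $Q$ is good for the parameters $(\eps',\eta')$. This part of the argument is deterministic.

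\underline{Proof of the upper bound.} Write $F=F^+$ and $K=W_{\eps'}[0,\zeta]\cap Q$, which we may assume nonempty. Let $I$ be the union of the blocks that meet $[0,\zeta]$ and during which $\beta$ comes within distance $2dh$ of $Q$. Then
\begin{equation}\label{I+}
\ell\le|I|\le\mu_\zeta(Q)+\eta^{b+2}+\ell\le\mu_\zeta(Q)+(\eta')^b .
\end{equation}
Let $T$ be admissible for $(K,e)$, and use the notation of Lemma~\ref{lem.cut}. We consider only those $z$ for which $K\cap Q_z^+\ne\emptyset$. For these, $\beta(I)$ meets $B_z$, and $\mu_\zeta(Q_z^+)\le\mu_I(Q_z^+)$.

We first discard a negligible part of the charge. Call $z$ \emph{exceptional} if $Q_z^+$ is bad or $\mu_I(Q_z^+)<\eta^{b-1}h^2$. We always have $\gamma_z\le Ch^2$. So \eqref{good+}, Lemma~\ref{lem.bad} and (iv) give
\begin{equation}\label{exc}
\sum_{z\text{ exceptional}}\gamma_z\le C\eta^{b-3d}|I|=C\eta^{12}|I|,\qquad
\gamma_z\le C\eta\,\mu_I(Q_z^+)\ \text{ for the other }z .
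\end{equation}
Let $\Xi(s)=\sum_{w\text{ exceptional}}\gamma_w\,(h\vee|\beta_s-w|)^{-2}$. By (iv), $\av\Xi\le C\eta^7$. Call $z$ \emph{regular} if it is not exceptional, and if $\beta_s\in Q_z^+$ for some $s\in I$ with $\Theta(s)\le\eta^{-1/2}$ and $\Xi(s)\le\eta$. These two inequalities fail on a proportion at most $C\eta^6$ of $I$. Hence by \eqref{exc},
\begin{equation}\label{irr}
\sum_{z\text{ not regular}}\gamma_z\le C\eta^7|I| .
\end{equation}
Define $\Xi'$ as $\Xi$, but summing over all $w$ that are not regular. By (iv) again, $\av{\Xi'}\le C\eta^2$.

Let $z$ be regular. By \eqref{kernel} and \eqref{exc}, $D_z\le C\eta^{1/2}$. Lemma~\ref{lem.cut} then gives $\|e_z+RT_z\|_\infty\le1+\theta$, and in particular $|e_z|\le1+\theta$. Thus $\pm T_z/(1+\theta)$ is admissible for $(K\cap Q_z^+,\pm e_z/(1+\theta))$. Applying \eqref{good+} with both signs, we find that
\begin{equation}\label{fz}
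f_z:=\frac{q_z}{\eta\,\mu_I(Q_z^+)}\qquad\text{satisfies}\qquad|f_z|\le C\quad\text{and}\quad f_z\le F(e_z)+C\theta .
\end{equation}
Set $f(s)=\sum_{z\text{ regular}}f_z\ind(\beta_s\in Q_z^+)$. Then $|f|\le C$, and by \eqref{irr},
\begin{equation}\label{total}
\av{T,1}\le\eta|I|\,\big(\av f+C_\theta\eta^6\big).
\end{equation}

Suppose that $\beta_s$ is interior to some $Q_z^-$, that $\Theta(s)\le\eta^{-1/2}$, and that $\Xi'(s)\le\eta$. By (iii) and (v), this excludes a proportion at most $C\theta$ of $I$. The point $\beta_s$ lies in no enlarged cube other than $Q_z^+$. If $z$ is regular, then \eqref{kernel} gives
\[
|e_z-e-\K f(s)|\le C\eta\,\Theta(s)+C_\theta\,\Xi'(s)\le\theta ,
\]
and so $f(s)\le F(e+\K f(s))+C\theta$ by \eqref{fz}. Otherwise $f(s)=0$, and the same inequality holds since $F\ge0$. Therefore the negative part of $\omega=F(e+\K f)-f$ satisfies $\av{\omega_-}\le C\theta$. Lemma~\ref{lem.exp} and \eqref{subsuper} now give
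\[
\av f\le F(e)+\delta\LL F(e)+\tfrac32\av{\omega_-}+C\delta^{4/3}\le\big(1-\tfrac\delta2+C\delta^{4/3}\big)F(e).
\]
For small $\delta$, this and \eqref{total} yield $\av{T,1}\le\eta'F(e)|I|$. By \eqref{I+}, $Q$ is good.

\underline{Proof of the lower bound.} Write $F=F^-$. Let $I$ be the union of the blocks contained in $[0,\zeta]$ during which $\beta$ stays in $Q$, at distance more than $2dh$ from $\partial Q$. Then $\mu_I\le\mu_\zeta$ and
\begin{equation}\label{I-}
|I|\ge\mu_\zeta(Q)-(\eta')^b .
\end{equation}
We may assume that $I$ is nonempty. Call $z$ \emph{usable} if $Q_z^-$ is good, if $\mu_I(Q_z^-)\ge\eta^{b-1}h^2$, and if there is $s_z\in I$ with $\beta_{s_z}\in Q_z^-$ and $\Theta(s_z)\le\eta^{-1/2}$. Such cubes lie in $Q$. By (iv), $\mu_I(Q_z)\le C\eta^{-5}h^2$ for every $z$. So Lemma~\ref{lem.bad} and (iii)--(v) show that $\beta_s$ lies in a usable cube $Q_z^-$, except for a proportion at most $C\theta$ of $s\in I$.

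Fix $e\in U$ and let $\alpha=F(e)>0$. Since $|\nabla g|\le1$, the ball $\B(e,\alpha/2)$ is contained in $U$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/4]$ and supported in $[0,1/2)$. Define
\[
\widetilde F(y)=\chi(|y|)\,\frac{F(e+\alpha y)}{\alpha}\in[0,3/2].
\]
The first three derivatives of $\widetilde F$ are bounded uniformly in $e\in U$. Moreover $\widetilde F(0)=1$ and $\LL\widetilde F(0)=\LL F(e)/\alpha\ge-1/2$.

To numbers $f_z\in[0,3/2]$, indexed by the usable $z$, associate the function $f(s)=\sum_zf_z\ind(\beta_s\in Q_z^-)$. By Brouwer's theorem they can be chosen so that
\begin{equation}\label{fixed}
f_z=(1-\theta)\ \chi\big(\K_*f(s_z)\big)\ \widetilde F\big(\K f(s_z)\big)\qquad\text{for every usable }z .
\end{equation}
If $z$ is usable and $\beta_s\in Q_z^-$, then by \eqref{kernel} the values of $\K f$ at $s$ and $s_z$ differ by at most $C\eta^{1/2}$, and so do those of $\K_*f$. By (i) with $p=4$, we have $\K_*f\le1/8$ outside a proportion $C\delta^2$ of $I$. Hence $\omega=\widetilde F(\K f)-f$ satisfies $\av{|\omega|}\le C\delta^2$. Lemma~\ref{lem.exp}, applied to $\widetilde F$ at the origin, gives
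\begin{equation}\label{meanf}
\av f\ge1-\tfrac\delta2-C\delta^{4/3}.
\end{equation}

We now place the charges. Call $z$ \emph{charged} if $f_z>0$, and in that case set $e_z=e+\alpha\K f(s_z)$. By \eqref{fixed}, we have $\K_*f(s_z)\le1/2$, $e_z\in U$ and $\alpha f_z\le(1-\theta)F(e_z)$. So \eqref{good-} provides a positive measure $\nu_z$, admissible for $(W_{\eps'}[0,\zeta]\cap Q_z^-,e_z)$, of mass exactly $\eta\alpha f_z\,\mu_I(Q_z^-)$. The sum $\nu=\sum_z\nu_z$ has mass $\eta\alpha|I|\av f$. We claim that
\begin{equation}\label{field}
\|e+R\nu\|_\infty\le1+C_\theta\eta^{1/2}.
\end{equation}

Let $x\in\R^d$. If $x\in Q_z$ with $z$ charged, set $\rho=h$ and let $\mathcal Z$ be the set of charged points other than $z$. Otherwise, let $z$ be a charged point nearest to $x$, set $\rho=h+|x-z|$, and let $\mathcal Z$ be the set of all charged points. In both cases, for $w\in\mathcal Z$, the distance from $x$ to $Q_w^-$ is at least $(\rho+|z-w|)/C_\theta$. Therefore
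\[
|k(x-y)-k_\rho(\beta_{s_z}-y')|\le\frac{C_\theta\,\rho}{(\rho+|\beta_{s_z}-y'|)^3}\qquad\text{for all }y,y'\in Q_w^- .
\]
Summing over $w$, and using \eqref{kernel} with $\Theta(s_z)\le\eta^{-1/2}$, we get
\[
\sum_{w\in\mathcal Z}R\nu_w(x)=\alpha\eta\int_Ik_\rho(\beta_{s_z}-\beta_u)f(u)\,du+O(C_\theta\eta^{1/2}).
\]
(In the first case, the contribution of $Q_z^-$ to the integral is part of the error.) In the first case, $e+R\nu(x)$ is thus within $C_\theta\eta^{1/2}$ of $e_z+R\nu_z(x)$, which has norm at most one for almost every $x$. In the second case, it is within $C_\theta\eta^{1/2}$ of $\B(e,\alpha/2)\subset U$, because $\K_*f(s_z)\le1/2$. This proves \eqref{field}.

Since $U$ is at positive distance from the unit sphere, \eqref{field} shows that $(1-\theta)\nu$ is admissible for $(W_{\eps'}[0,\zeta]\cap Q,e)$. By \eqref{meanf}, its mass is at least $\eta'F(e)|I|$ when $\delta$ is small. By \eqref{I-}, $Q$ is good. \hfill$\square$

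\subsection{Proofs of Lemmas~\ref{lem.bad} and~\ref{lem.exp}}\label{sec.lemmas}

\begin{proof}[\bf Proof of Lemma~\ref{lem.bad}]
All sums are over lattice points in $\B(0,d)$. Let $\tau_z$ be the hitting time of $B_z$, and $\tau_z'$ the first exit time from $\B(z,\sqrt h)$ after $\tau_z$. By \eqref{hit}, $\sum_z\bP_y(\tau_z<\infty)\le Ch^{-2}$ for every $y$. Given that $\tau_z<\infty$, the probability of a return to $B_z$ after $\tau_z'$ is at most $C\sqrt h$. So the expected number of $z$ with such a return is at most $Ch^{-3/2}$.

Let $E_z$ be the event that $\tau_z\le\zeta$ and that $Q_z^\pm$ is bad for the path $\beta[\tau_z,\tau_z'\wedge\zeta]$. It is determined at time $\tau_z'$. If there is no return, it occurs exactly when $Q_z^\pm$ is bad. By the strong Markov property and $H^\pm(\eps,\eta)$, its conditional probability given the past at time $\tau_z$ is at most $\eta^A+C\sqrt h\le2\eta^A$.

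If $|z-w|>2\sqrt h$ and $\tau_z\le\tau_w<\infty$, then $\tau'_z\le\tau_w$. Applying the strong Markov property at $\tau_w$, $\tau'_z$ and $\tau_z$, we get
\[
\sum_{|z-w|>2\sqrt h}\bP_x(E_z\cap E_w)\le C\eta^{2A}h^{-4}.
\]
By \eqref{hit}, the remaining pairs contribute at most $Ch^{-3}$. Thus the second moment of $h^2\sum_z\ind_{E_z}$ is at most $C\eta^{2A}$. Since $\eta^b\ell=\eta^{5b}$, the conclusion fails with probability at most $C\eta^{2A-10b}+C\eta^{-5b}\sqrt h\le\eta^{A+1}$.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem.exp}]
Put $X=\K f$, $u=f-F(e)$ and $x=\av{|\omega|}$. By (i), $\|X\|_4+\|\Psi\|_4\le C\sqrt\delta$. Since $\omega$ is bounded and $u=F(e+X)-F(e)-\omega$, we have $\|u\|_4\le C(\sqrt\delta+x^{1/4})$. Using (i) again,
\begin{equation}\label{XPsi}
\|X-F(e)\Psi\|_2=\|\K u\|_2\le C(\delta+\sqrt\delta\,x^{1/4}).
\end{equation}
Let $\mathcal E=\delta^{3/2}+\delta x^{1/4}+\sqrt\delta\,x^{3/4}$. Taylor's formula, \eqref{XPsi} and (ii) give
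\[
\av f+\av\omega=\av{F(e+X)}=F(e)+\nabla F(e)\cdot\av X+\tfrac\delta2F(e)^2\Delta F(e)+O(\mathcal E).
\]
Since $k_h$ is odd, $\av\Psi=0$ and $\av X=-\av{f\Psi}=-\av{u\Psi}$. Now $u=\nabla F(e)\cdot X-\omega+O(|X|^2)$, and $\av{|\omega||\Psi|}\le\|\omega\|_{4/3}\|\Psi\|_4\le C\sqrt\delta\,x^{3/4}$. So \eqref{XPsi} and (ii) give
\[
\av X=-\delta F(e)\nabla F(e)+O(\mathcal E).
\]
Hence $\av f+\av\omega=F(e)+\delta\LL F(e)+O(\mathcal E)$. By Young's inequality, the error is at most $x/2+C_1\delta^{4/3}$.
\end{proof}

\section{The Field of the Occupation Measure}\label{sec.field}

\subsection{A moment estimate}

We keep the parameters \eqref{param} and set $t_\eta=\eta^{-3A}$. Extend $\beta$ to negative times with an independent Brownian motion, and define the stationary processes
\begin{align*}
\Psi_0(s)&=\int_{|u-s|\le\ell^2}k_h(\beta_s-\beta_u)\,du,&
S_0(s)&=\sup_{r\ge h}\Big|\int_{|u-s|\le\ell^2}k_r(\beta_s-\beta_u)\,du\Big|,\\
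\Lambda(s)&=\int_{\ell^2\le|u-s|\le t_\eta}\frac{du}{|\beta_s-\beta_u|^2},&
\Theta_0(s)&=\sup_{r\ge h}\frac1{r^2}\int_{|u-s|\le\ell^2}\ind(|\beta_s-\beta_u|\le r)\,du .
\end{align*}

\begin{lemma}\label{lem.moments}
As $\eta\to0$, one has $\eta^2\,\bE[\Psi_0\otimes\Psi_0]\to\delta\,\Id$. For every $p<\infty$ and all small $\eta$,
\[
\|S_0\|_{L^p(\bP)}\le C_p\sqrt N\qquad\text{and}\qquad\|\Theta_0+\Lambda\|_{L^p(\bP)}\le\eta^{-1/8},
\]
where $C_p$ depends only on $p$ and $d$.
\end{lemma}

\begin{proof}[\bf Proof]
Take $s=0$ and $\beta_0=0$, and consider first the positive times. The law of
\[
Y_r=\int_{r^2}^\infty|\beta_u|^{-2}\,\ind(|\beta_u|\le r)\,du
\]
does not depend on $r$. With the clock $\int|\beta_u|^{-2}du$, the process $\log|\beta_u|$ is a linear Brownian motion with drift $(d-2)/2$. So $Y_1$ is the time spent below zero by such a process started from $\log|\beta_1|$, and it has moments of all orders. Since $\int_1^2|\beta_u|^{-2}du\le1+Y_1$, scaling and Minkowski's inequality give
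\begin{equation}\label{clock}
\Big\|\int_{t_1}^{t_2}|\beta_u|^{-2}du\Big\|_{L^p(\bP)}\le C_p\big(1+\log(t_2/t_1)\big).
\end{equation}
In particular $\|\Lambda\|_{L^p(\bP)}=O(\log(1/\eta))$.

Let $Y_*$ be the maximum of $Y_r$ over the $O(N)$ radii $r=2^jh\le2$, $j\ge0$. Then $\|Y_*\|_{L^p(\bP)}\le C_nN^{1/n}$ for every $n\ge p$. The total time spent in $\B(0,r)$ is at most $r^2(1+Y_r)$. So the positive times contribute at most $C(1+Y_*)$ to $\Theta_0$, and the last bound of the lemma follows.

The map $x\mapsto x/|x|$ has Laplacian $-(d-1)k(x)$, and its differential has squared Hilbert--Schmidt norm $(d-1)/|x|^2$. By It\^o's formula, for $h^2\le t_1\le t_2$,
\[
\int_{t_1}^{t_2}k(\beta_u)\,du=\frac2{d-1}(M_{t_2}-M_{t_1})+O(1),
\]
where $M$ is a vector martingale with total quadratic variation $(d-1)\int|\beta_u|^{-2}du$. Hence, for $r=2^jh\le2$,
\begin{equation}\label{ito}
\Big|\int_0^{\ell^2}k_r(\beta_u)\,du-\frac2{d-1}\big(M_{\ell^2}-M_{r^2\wedge\ell^2}\big)\Big|\le C+Y_* .
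\end{equation}
Between two consecutive radii the integral changes by at most $C(1+Y_*)$, and for $r\ge1$ its norm is at most one. The bound on $S_0$ follows from \eqref{clock}, \eqref{ito} and the Burkholder--Davis--Gundy inequality.

Finally $\bE|\beta_u|^{-2}=1/((d-2)u)$ and $\log(\ell^2/h^2)\sim2N$. So \eqref{ito} with $r=h$ gives
\[
\bE\Big|\int_0^{\ell^2}k_h(\beta_u)\,du\Big|^2\sim\frac{8N}{(d-1)(d-2)} .
\]
The two time directions are independent, and the law of each is invariant under orthogonal maps. Therefore $\bE[\Psi_0\otimes\Psi_0]=(2\sigma_d^2+o(1))N\,\Id$, and $2\sigma_d^2N\eta^2=\delta$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem.path}}

We exclude a bounded number of events, each of probability at most $\eta^{A+2}$, uniformly in the starting point.

\paragraph{Geometric estimates.} By \eqref{hit}, the probability that $\beta$ visits $\B(0,d)$ after time $t_\eta-1$ is at most $Ct_\eta^{-1/2}$. So we may assume that all blocks lie in $[0,t_\eta]$. By Gaussian tail bounds, we may also assume that on any interval of length $h^2$ in $[0,t_\eta]$ the path oscillates by at most $\eta^{-2}h$, and on any interval of length $\ell$ by at most $\eta^{-2}\sqrt\ell=\eta^{2b-2}$. This gives the count in (iv), and shows that $\beta(I)\subset\B(0,2d)$.

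During a block that comes within $2dh$ of $\partial Q$, the path stays within $2\eta^{2b-2}$ of $\partial Q$. The expected time spent in that layer is at most $C\eta^{2b-2}$ from any starting point. So \eqref{khas} gives the first assertion of the lemma.

For fixed $y$, apply \eqref{khas} to $V(x)=(h\vee|y-x|)^{-2}\ind(|x|\le2d)$, for which one can take $m=CN$. The bound in (iv), even divided by a constant, fails at $y$ with probability at most $2\exp(-c\eta^{-3})$. Take a union bound over the $O(e^{dN})$ points of $h\Z^d\cap\B(0,3d)$. For any other $y$, the function $V$ is dominated by a constant times one of these. This proves (iv).

Whatever its starting point, a coordinate of $\beta_u$ is within $\theta h/2$ of $h(\Z+\frac12)$ with probability at most $C\theta(1+h/\sqrt u)$. So on a time interval of length $h^2$, the conditional expectation of the time excluded in (v) is at most $C\theta h^2$. Azuma's inequality, applied to the roughly $\ell/h^2$ such intervals in each $[j\ell,(j+1)\ell]\subset[0,t_\eta]$, proves (v).

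\paragraph{Averages over blocks.} The processes $S_0^{16}/N^8$ and $\Psi_0\otimes\Psi_0/N$ are stationary, are bounded in every $L^n(\bP)$, and have range of dependence $2\ell^2$. By the Marcinkiewicz--Zygmund inequality, their averages over an interval of length $\ell$ differ from their means by $O(\sqrt\ell)$ in every $L^n(\bP)$. By Minkowski's inequality, the average of $(\Theta_0+\Lambda)^{8b}$ has norm at most $\eta^{-b}$ in $L^n(\bP)$.

There are at most $t_\eta/\ell$ possible blocks, which is a fixed power of $1/\eta$. Use Markov's inequality with $n$ large, and a union bound. We may then assume that on every block, and hence on every $I$,
\begin{equation}\label{averages}
\|S_0\|_{16}\le C\sqrt N,\qquad |\eta^2\av{\Psi_0\otimes\Psi_0}-\delta\,\Id|\le\delta^2/2,\qquad\|\Theta_0+\Lambda\|_{8b}\le\eta^{-1/4}.
\end{equation}

Set $S=\Theta+\eta^{-1}\K_*1$. If $s$ is at distance at least $\ell^2$ from the ends of its block, then at $s$,
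\[
\Theta\le\Theta_0+\Lambda,\qquad|\Psi-\eta\Psi_0|\le\eta\Lambda,\qquad S\le S_0+\Theta_0+2\Lambda .
\]
The other times form a proportion $2\ell\le2\eta^{84}$ of $I$, and there $S\le2\eta^{-5}$ by (iv). So \eqref{averages} gives (ii), (iii), and $\|S\|_{16}\le C\sqrt N$.

\paragraph{The operator bound.} Let $I_0=\{S\le\sqrt N\}$, and $I_j=\{2^{j-1}\sqrt N<S\le2^j\sqrt N\}$ for $j\ge1$. Then $\av{\ind_{I_j}}\le C2^{-16j}$. The value $S(s)$ depends on $s$ only through $\beta_s$. We may assume the same of $f$, by taking its conditional expectation on $I$ given $\beta_s$.

Let $n=i\vee j$, and apply Lemma~\ref{lem.T1} to $\mu_I$ with $\lambda=2^n\sqrt N$. Since $\eta\sqrt N\le C\sqrt\delta$, we obtain
\[
\|\ind_{I_i}\K_*(f\ind_{I_j})\|_p\le C2^n\sqrt\delta\,\|f\ind_{I_j}\|_p\qquad\text{for }p\in\{2,4,8\}.
\]
Now let $p\in\{2,4\}$. If $n=j$, apply H\"older's inequality to the right side. If $n=i$, apply it to the left side, and then use the bound with exponent $2p$. In both cases,
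\[
\|\ind_{I_i}\K_*(f\ind_{I_j})\|_p\le C2^n\sqrt\delta\,\av{\ind_{I_n}}^{1/(2p)}\|f\|_{2p}\le C2^{-n}\sqrt\delta\,\|f\|_{2p}.
\]
Summing over $i$ and $j$ proves (i). \hfill$\square$

\section{Proof of Theorem~\ref{theo.main}}\label{sec.final}

Fix $a$, $A$, $\delta$ and a small $\eta_0$ as in Proposition~\ref{prop.step}. We start the two inductions from crude bounds, iterate them to get Proposition~\ref{prop.dev}, and deduce the theorem.

\paragraph{Starting the induction.} The Brownian path has zero two-dimensional Hausdorff measure \cite{CT}. By transience and \eqref{content}, $\gamma(W_\eps[0,\infty)\cap\B(0,2d))$ tends to zero $\bP_0$-almost surely as $\eps\to0$. By the strong Markov property at the hitting time of $\B(0,d)$, this variable stochastically dominates $\gamma(W_\eps[0,\zeta]\cap Q)$ under every $\bP_x$. The right side of \eqref{good+} for $Q$ is at least $c\eta_0^{b+1}$. Hence $H^+(\eps_0,\eta_0)$ holds for some $\eps_0\in(0,1]$.

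For the lower bound take $\eps_0=1$. If $\mu_\zeta(Q)>0$, then $W_1[0,\zeta]\cap Q$ contains a ball whose radius depends only on $d$. A small multiple of Lebesgue measure on that ball is admissible for every $e\in U$. So $Q$ can be bad only if $\mu_\zeta(Q)\ge c/\eta_0$. By \eqref{khas}, $H^-(1,\eta_0)$ holds when $\eta_0$ is small.

\paragraph{The iteration.} Fix a sign and let $\lambda=1-\delta/2\pm\delta^{5/4}<1$. Proposition~\ref{prop.step} gives $H^\pm(\eps_j,\eta_j)$ for all $j$, where
\[
\eta_j=\lambda^j\eta_0,\qquad\log\frac1{\eps_{j+1}}=\log\frac1{\eps_j}+\frac{\delta}{2\sigma_d^2\,\eta_j^2}+O(1).
\]
Summing the geometric series,
\begin{equation}\label{rate}
\lim_{j\to\infty}\eta_j^2\log\frac1{\eps_j}=\frac{\delta}{2\sigma_d^2(\lambda^{-2}-1)}=\frac{1+O(\delta^{1/4})}{2\sigma_d^2}.
\end{equation}

Let $Q_t$ be the cube with centre $\beta_0$ and side $L=\sqrt t\,\log t$. It contains $W_r[0,t]$ except with probability at most $Ce^{-c(\log t)^2}$, and in that case $\mu_t(Q_t)=t$. For the upper bound, choose $j$ with $\eps_{j+1}<r/L\le\eps_j$. For the lower bound, choose $j$ with $\eps_j\le r/L<\eps_{j-1}$. Since $\log(L/r)\sim\frac12\log t$, in both cases \eqref{rate} gives, for large $t$,
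\[
\eta_j=\frac{1+O(\delta^{1/4})}{\sigma_d\sqrt{\log t}}\qquad\text{and}\qquad\eta_j^bL^2=o(t).
\]
Apply $H^\pm(\eps_j,\eta_j)$ to $Q_t$, and use monotonicity in the radius of the sausage. Extend $F^-$ by zero outside $U$. Except with probability at most $C_A(\log t)^{-A/2}$, we get for all $|e|\le1$,
\[
(1-C\delta^{1/4})\frac{F^-(e)}{\sigma_d}\le\frac{\sqrt{\log t}}t\gamma_+(W_r[0,t],e)\le\frac{\sqrt{\log t}}t\gamma(W_r[0,t],e)\le(1+C\delta^{1/4})\frac{F^+(e)}{\sigma_d}.
\]
Both $F^+$ and $F^-$ converge to $g$ uniformly on $\B(0,1)$ as $a\to0$. Choosing $a$ small, then $\delta$ small, and $A>2n$ proves Proposition~\ref{prop.dev}.

\paragraph{From deviations to the strong law.} Proposition~\ref{prop.dev} and the Borel--Cantelli lemma give \eqref{SLLN.e} almost surely, uniformly in $e$, along each sequence $t_j=(1+1/i)^j$ with $i\ge1$. Both capacities are nondecreasing in $t$. Letting $i\to\infty$ gives the almost sure convergence.

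By \eqref{content}, the normalised capacities are at most $C\sqrt{\log t}\,(r+\sup_{s\le t}|\beta_s-\beta_0|)^2/t$, uniformly in $e$. This variable has norm $O(\sqrt{\log t})$ in $L^{2p}(\bP)$. The convergence in $L^p$ therefore follows from Proposition~\ref{prop.dev} with $n>p$ and the Cauchy--Schwarz inequality. Finally, \eqref{SLLN} is the case $e=0$, since $g(0)=1/\rho_d$. \hfill$\square$

\end{document}
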